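# Quasiconvexity suffices in planar nonlinear elasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a planar stored energy have $p$-growth, $p\ge2$, and blow up at an arbitrary prescribed rate as the determinant tends to zero. We prove that its integral is weakly lower semicontinuous if and only if it is quasiconvex in Morrey's sense, and that the relaxation is always given by the quasiconvex envelope. This solves, in the plane and for this growth class, Ball's problem on the existence of minimizers for quasiconvex energies. We also solve the planar Ball–Evans approximation problem with convergence of the singular energy.

## 1. Results

Fix $1<p<\infty$ and a convex nonincreasing function $\theta:(0,\infty)\to[1,\infty)$ with $\theta(0+)=\infty$. For $A\in\mathbb R^{2\times2}$ put
$$\Phi(A)=|A|^p+\theta(\det A)\ \text{ if }\det A>0,\qquad \Phi(A)=+\infty\ \text{ otherwise}.$$
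Let $W$ be continuous on $\{\det>0\}$, equal to $+\infty$ elsewhere, and satisfy
$$c\,\Phi-C\le W\le C\,\Phi. \tag{1}$$
Thus $W$ has standard $p$-growth away from $\det=0$. Its blow-up may be logarithmic, polynomial, exponential or faster. With $B_r=B(0,r)$, define
$$W^{qc}(A)=\inf\Big\{\frac1{|B_1|}\int_{B_1}W(Dv):\ v\text{ Lipschitz},\ v=Ax\text{ on }\partial B_1\Big\}.$$
Morrey's quasiconvexity is the condition $W=W^{qc}$. We write $J_u=\det Du$.

**Theorem A.** Let $p\ge2$, let $W$ satisfy (1), and let $\Omega\subset\mathbb R^2$ be a bounded Lipschitz domain.

1. If $u_j\rightharpoonup u$ in $W^{1,p}(\Omega;\mathbb R^2)$, then $\liminf\int_\Omega W(Du_j)\ge\int_\Omega W^{qc}(Du)$.
2. Every $u\in W^{1,p}$ is the weak limit of maps $u_j\in u+W^{1,p}_0$ with $\int_\Omega W(Du_j)\to\int_\Omega W^{qc}(Du)$.

In particular, $\int_\Omega W(Du)$ is sequentially weakly lower semicontinuous on $W^{1,p}$ **if and only if $W$ is quasiconvex**.

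The direct method now gives existence.

**Corollary.** Suppose also that $W$ is quasiconvex. Let $u_0$ have finite energy, let $\Gamma\subset\partial\Omega$ have positive length, and let $\ell\in(W^{1,p})^*$. Then $\int_\Omega W(Du)-\ell(u)$ attains its minimum among maps with $u=u_0$ on $\Gamma$.

Say that $u_n\to u$ *in energy* if $Du_n\to Du$ in $L^p$ and $\theta(J_{u_n})\to\theta(J_u)$ in $L^1$. By Vitali's theorem, this is equivalent to convergence of $Du_n$ in measure together with equi-integrability of $\Phi(Du_n)$. It implies $W(Du_n)\to W(Du)$ in $L^1$.

**Theorem B.** Let $1<p<\infty$, and let $u\in W^{1,p}(\Omega;\mathbb R^2)$ be a homeomorphism between bounded planar domains with $\int_\Omega\Phi(Du)<\infty$. Then there are homeomorphisms $u_n$, piecewise affine on locally finite triangulations of $\Omega$, that converge to $u$ uniformly and in energy. If $\theta(t/2)\le C\theta(t)$, as for powers and logarithms, one can also arrange $u_n(\Omega)=u(\Omega)$ and $u_n-u\in W_0^{1,p}$.

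### Previous results

For finite integrands of $p$-growth, Theorem A is classical [Mo, AF]. Under determinant blow-up, Ball [B1] proved existence for polyconvex energies, and quasiconvexity is known to be necessary for lower semicontinuity [BM]. Existence for quasiconvex energies is Problem 1 in Ball's list [B2], where it is posed in three dimensions. The obstacle is that the usual cut-off does not preserve the sign of the determinant. The best results I know are the following.

- Benešová–Kružík [BKr] and Benešová–Kampschulte [BKa] constructed planar cut-offs for uniformly bi-Lipschitz and uniformly quasiconformal sequences, respectively.
- Conti–Dolzmann [CD] proved the upper bound A(2) in all dimensions, under a submultiplicativity condition on $\theta$. They obtained the lower bound when $W^{qc}$ is polyconvex.
- Astala, Faraco, Guerra, Koski and Kristensen [AFGKK] proved planar lower semicontinuity under distortion bounds on the sequence and under *principal quasiconvexity*. This strengthening of Morrey's condition fails even for some polyconvex functions.

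Theorem A needs no strengthening of quasiconvexity and no additional hypothesis on the sequence. The range $p\ge2$ is optimal: for $p<2$, orientation-reversing maps are weak limits of maps with determinant one [KRW].

For the Ball–Evans problem, Iwaniec–Kovalev–Onninen [IKO] and Hencl–Pratelli [HP] proved approximation in the $W^{1,p}$ norm, which does not control $\theta(J)$. Daneri–Pratelli [DP] obtained such control for bi-Lipschitz $u$. Pratelli [Pr] approximated a map and its inverse in $W^{1,1}$. Theorem B assumes only finite energy.

The present results do not cover three dimensions, incompressible materials, or growth outside (1). In particular, the distortion-type coercivity class of [AFGKK] is different from ours.

### Method

The main step, Proposition 3, replaces $u$ on the preimage of a disc by a locally bi-Lipschitz map whose energy density is bounded pointwise by a maximal function. Transferring an extension problem to a half-plane by a conformal map is a familiar device; see [K]. The new ingredient is Lemma 2, an extension with prescribed lower bounds on the Jacobian. Repeated replacement on preimages of target cells follows the scheme of [IKO], and the final blow-up argument is that of [FM].

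Throughout, $M$ is the Hardy–Littlewood maximal operator, $\mathbb R^2=\mathbb C$, and $\mathbb D=B_1$.

## 2. Maps with positive Jacobian

Call $u\in W^{1,p}_{loc}(\Omega;\mathbb R^2)$ *admissible* if $J_u>0$ a.e. and, in case $p<2$, $u$ is continuous and injective. For $p\ge2$ continuity is automatic [VG].

**Lemma 1.** Let $u$ be admissible.

(a) For open $U\Subset\Omega$, $u(\overline U)\subset\operatorname{conv}u(\partial U)$.

(b) If $B=B(x,2|x-x'|)\subset\Omega$, then $|u(x)-u(x')|\le C|x-x'|\,|B|^{-1}\int_B|Du|$. Moreover, $u$ is differentiable a.e.

(c) Let $U\Subset\Omega$ be a disc, and let $Y$ be a component of $\mathbb R^2\setminus u(\partial U)$ on which the degree of $u$ is one. Taking preimages in $U$, the fibres over $Y$ are connected, and
$$\int_{u^{-1}(E)}J_u\le|E|\qquad\text{for Borel }E\subset Y. \tag{2}$$
For every $y$ and almost every $r$ with $\overline{B(y,r)}\subset Y$, the set $D=u^{-1}(B(y,r))$ is a Jordan domain, and $u:\partial D\to\partial B(y,r)$ is an orientation-preserving homeomorphism.

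For injective $u$, the conclusions of (c) also hold with $U=\Omega$ and $Y=u(\Omega)$.

*Proof.* For injective maps, (a) and (c) follow from invariance of domain and the area formula. For $p\ge2$, mollification gives
$$\int_U\chi(u)J_u=\deg(u,U,Y)\int\chi$$
for any open $U\Subset\Omega$, any component $Y$ of $\mathbb R^2\setminus u(\partial U)$, and any $\chi\in C_c(Y)$. This proves (2). It also shows that the degree is positive at each point of $u(U)\setminus u(\partial U)$, which gives (a). Fibres in (c) are connected because a disconnected fibre would force the degree to be at least two.

By (a), $\operatorname{osc}_{B(x,\rho)}u\le\int_{\partial B(x,\rho)}|Du|$ for almost every $\rho$. Integrating in $\rho$ gives the inequality in (b). Stepanov's theorem then gives differentiability.

It remains to finish (c). A point where $u$ is differentiable with $J_u>0$ is isolated in its fibre, so it is the entire fibre. Hence all nontrivial fibres over $Y$ lie in one null set. By the coarea formula [MSZ] for $|u-y|$, this set meets $\Gamma_r=u^{-1}(\partial B(y,r))$ in zero length for almost every $r$. A nontrivial continuum has positive length. For these $r$, therefore, $u$ is a continuous bijection of the compact set $\Gamma_r$ onto the circle.

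So $\Gamma_r$ is a Jordan curve. Its interior $D$ maps into $B(y,r)$ by (a). The image of the connected set $\overline U\setminus\overline D$ avoids the circle and contains $u(\partial U)$, so it lies outside the disc. Orientation is preserved because the degree is one. ∎

We will glue maps using a standard fact: a function in $W^{1,p}(D)\cap C(\overline D)$ that vanishes on $\partial D$ belongs to $W_0^{1,p}(D)$.

## 3. An extension with prescribed lower bounds on area

In Sections 3 and 4, $I$ ranges over the closed dyadic intervals of length at most one, and $P_I=I\times[|I|/2,|I|]$. Two intervals are *neighbours* if one is a half of the other, or if they have equal length and a common endpoint.

**Lemma 2.** Let $N\in\mathbb N$ and $\Lambda\ge1$. Let $\psi$ be an increasing homeomorphism of $\mathbb R$ with $\psi(s+N)=\psi(s)+N$ and $|\psi(s)-s|\le1$. Let $t_I,m_I>0$ be invariant under $I\mapsto I+N$, and assume:

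- **(E1)** $t_I=1$ if $|I|=1$; $t_{I'}\le t_I$ if $I'\subset I$; $t_I\le\Lambda t_{I'}$ for neighbours; and $\max_{|I|=2^{-n}}t_I\to0$.
- **(E2)** $|\psi(I)|\le\Lambda t_I$.
- **(E3)** For every interval $K$ of length $r\le1$,
$$\sum\{m_I:\ t_I\le r,\ \psi(I)\cap K\ne\emptyset\}\le\Lambda r^2.$$

Then $\psi$ extends to a homeomorphism $G$ of $\{(s,y):y\ge0\}$ that commutes with translation by $N$, is locally bi-Lipschitz for $y>0$, is the identity for $y\ge3$, and satisfies
$$|DG|\le C\frac{t_I}{|I|},\qquad J_G\ge c\frac{m_I}{|I|^2}\qquad\text{a.e. on }P_I. \tag{3}$$
For $1\le y\le3$ we have $|DG|\le C$ and $J_G\ge c$. The constants depend only on $\Lambda$.

The top edge of $P_I$ will be mapped to the outline of a tower of height about $t_I$. As $y$ decreases, the tower splits in two, and its entire outline moves inward by at least a multiple of $m_I/t_I$. Condition (E3) provides the room for this.

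*Proof.* Increasing $\Lambda$ and the numbers $m_I$ with $|I|=1$, we may assume $m_I\ge1$ for those intervals. Put $\delta_I=m_I/t_I$.

**Step 1: heights.** Consider a chain $I=I_0\supsetneq I_1\supsetneq\cdots$. The intervals $\psi(I_j)$ have a common point. By (E3), the terms with $r/2<t_{I_j}\le r$ contribute at most $2\Lambda r$ to $\sum_j\delta_{I_j}$. The whole sum is therefore at most $4\Lambda t_I$. Set
$$h_I=\kappa\Big(t_I+\sup_{\text{chains}}\sum_j\delta_{I_j}\Big),\qquad \kappa=\frac1{2(1+4\Lambda)}.$$
Then $\kappa t_I\le h_I\le t_I/2$.

For an endpoint $a$ of $I$, let $I^*$ be the other interval of the same length with endpoint $a$, and put
$$g_I(a)=g_{I^*}(a)=\varepsilon(h_I+h_{I^*}).$$
By (E1), we can fix $\varepsilon=\varepsilon(\Lambda)$ so that $g_I(a)\le h_I/2$ always. If $I'$ is the half of $I$ with endpoint $a$, then
$$h_I-h_{I'}\ge\kappa\delta_I,\qquad g_I(a)-g_{I'}(a)\ge\varepsilon\kappa\delta_I. \tag{4}$$
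All the heights attached to $I$ or to its halves lie in $[\lambda t_I,t_I/2]$, where $\lambda=\varepsilon\kappa/\Lambda$.

**Step 2: walls.** Introduce a symbol $a$ for every dyadic rational $a$, with position $a$. For each $I=[a,b]$, introduce symbols $I^-$ and $I^+$, with positions $a$ and $b$. Write $\bar\sigma$ for the position of a symbol $\sigma$.

Order the symbols by position. At a common position $a$, list first the symbols $I^+$ by increasing $|I|$, then $a$, and then the symbols $I^-$ by decreasing $|I|$. Say that $I^-$, $I^+$ and the midpoint of $I$ *belong to* $I$. Each symbol belongs to at most one interval.

For $r=2^{-k}\le1$, give $\sigma$ the weight $\mu_r(\sigma)=m_I/r$ if it belongs to an interval $I$ with $\lambda t_I\le2r$. Otherwise give it weight zero. Put $\sigma$ in bin $j$ if $jr\le\psi(\bar\sigma)<(j+1)r$. By (E3) at scale $\min(1,2r/\lambda)$, the total weight in each bin is at most $C_1r$. For $\sigma$ in bin $j$, define
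$$X_\sigma(r)=jr+\frac1{C_1}\Big(\frac{\mu_r(\sigma)}2+\sum_{\sigma'<\sigma,\ \sigma'\text{ in bin }j}\mu_r(\sigma')\Big).$$
If $\sigma<\sigma'$, whether or not they share a bin, then
$$X_{\sigma'}(r)-X_\sigma(r)\ge\frac{\mu_r(\sigma)+\mu_r(\sigma')}{2C_1}.$$

Interpolate linearly between dyadic values of $r$. The resulting functions $X_\sigma:(0,1]\to\mathbb R$ are $3$-Lipschitz and nondecreasing in $\sigma$, and they satisfy
$$|X_\sigma(h)-\psi(\bar\sigma)|\le h. \tag{5}$$
If $\sigma<\sigma'$ and at least one of them belongs to $I$, then
$$X_{\sigma'}(h)-X_\sigma(h)\ge c\,\delta_I\qquad(\lambda t_I\le h\le t_I). \tag{6}$$
Indeed, that symbol has weight at least $\delta_I/2$ at both dyadic levels adjacent to $h$. We call the graph $x=X_\sigma(h)$ a *wall*, and denote it simply by $\sigma$.

**Step 3: outlines.** Given walls $x_0\le\dots\le x_{k+1}$ and heights $\eta_0,\dots,\eta_k$, define the path
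$$[x_0,\eta_0,x_1,\eta_1,\dots,\eta_k,x_{k+1}]$$
as follows. It runs horizontally at height $\eta_0$ from $x_0$ to $x_1$, follows $x_1$ to height $\eta_1$, runs horizontally to $x_2$, and so on. Measure its length by $|dx|$ on horizontal pieces and by $|dh|$ on walls. For $I=[a,b]$, let
$$\gamma_I=[a,\ g_I(a),\ I^-,\ h_I,\ I^+,\ g_I(b),\ b].$$
Its length is comparable to $t_I$, by Step 1, (5) and (E2). Let $G$ map the top edge of $P_I$ onto $\gamma_I$ at constant speed.

**Step 4: filling $P_I$.** Let $o$ be the midpoint of $I$, and let $I_1,I_2$ be its left and right halves. For $0\le\tau\le1$, interpolate linearly between the two rows below.

| | $x_0$ | $\eta_0$ | $x_1$ | $\eta_1$ | $x_2$ | $\eta_2$ | $x_3$ | $\eta_3$ | $x_4$ | $\eta_4$ | $x_5$ |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $\tau=0$ | $a$ | $g_I(a)$ | $I^-$ | $h_I$ | $o$ | $h_I$ | $o$ | $h_I$ | $I^+$ | $g_I(b)$ | $b$ |
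| $\tau=1$ | $a$ | $g_{I_1}(a)$ | $I_1^-$ | $h_{I_1}$ | $I_1^+$ | $g_{I_1}(o)$ | $I_2^-$ | $h_{I_2}$ | $I_2^+$ | $g_{I_2}(b)$ | $b$ |

This gives ordered walls $x_i(h,\tau)$ and heights $\eta_i(\tau)$. The path at $\tau=0$ is $\gamma_I$. The path at $\tau=1$ is $\gamma_{I_1}$ followed by $\gamma_{I_2}$. Every intermediate path ascends along $x_1,x_3$ and descends along $x_2,x_4$. By (4) and (6), at all relevant heights,
$$\eta_i'\le-c\delta_I,\qquad \partial_\tau x_1,\ \partial_\tau x_3\ge c\delta_I,\qquad \partial_\tau x_2,\ \partial_\tau x_4\le-c\delta_I. \tag{7}$$

By (5) and (E2), the corners and the lengths of the nine pieces are $Ct_I$-Lipschitz functions of $\tau$. The total length $\mathcal L(\tau)$ is comparable to $t_I$; the lower bound holds because $\eta_1-\eta_0\ge ct_I$.

Let $\Gamma(\ell,\tau)$ be the parametrization by length. On a horizontal piece and on a wall piece, respectively, it has the form
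$$\Gamma=(\ell+q(\tau),\ \eta_i(\tau)),\qquad\text{or}\qquad \Gamma=(x_i(h,\tau),\ h)\ \text{ with }h=\pm\ell+q(\tau).$$
Here $q$ is $Ct_I$-Lipschitz, and the sign is $+$ on ascending walls. Thus $|\partial_\ell\Gamma|\le C$ and $|\partial_\tau\Gamma|\le Ct_I$. The determinant of $D\Gamma$ is $\eta_i'$ in the first case and $\mp\partial_\tau x_i$ in the second. By (7),
$$\det D\Gamma\le-c\delta_I\quad\text{a.e.}$$

Let $\beta_1:[0,1]\to[0,1]$ be the increasing bijection that is affine on each half and has $\beta_1(1/2)=\operatorname{length}(\gamma_{I_1})/\mathcal L(1)$. Put $\beta_\tau=(1-\tau)\mathrm{id}+\tau\beta_1$. Its slopes are comparable to one. Define
$$G\big(a+|I|\xi,\ |I|(1-\tau/2)\big)=\Gamma\big(\mathcal L(\tau)\beta_\tau(\xi),\tau\big).$$
Then $|DG|\le Ct_I/|I|$ and
$$J_G=-2|I|^{-2}\mathcal L\,\beta_\tau'\det D\Gamma\ge c|I|^{-2}t_I\delta_I.$$
This is (3).

The definitions agree across horizontal edges by the choice of $\beta_1$. On the vertical edge over $a$, the map is $(X_a(\eta_0(\tau)),\eta_0(\tau))$. This is the same from both sides, because $g_I(a)=g_{I^*}(a)$ in every generation.

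**Step 5: the strip $1\le y\le3$.** For $|I|=1$, fill $I\times[1,2]$ in the same way, with $y=2-\tau$ and $\beta_\tau=\mathrm{id}$, interpolating from $[a,1,a,1,b,1,b]$ to $\gamma_I$. All heights drop by at least $1/2$. Since $\delta_I\ge1$, (6) shows that the two inner walls move inward at speed at least $c$ and stay at distance at least $c$. Hence $|DG|\le C$ and $J_G\ge c$.

Now $G(s,2)=(\alpha(s),1)$, where $c\le\alpha'\le C$ and $|\alpha(s)-s|\le C$. For $2\le y\le3$ put
$$G(s,y)=\big((3-y)\alpha(s)+(y-2)s,\ 2y-3\big).$$
For $y\ge3$ put $G=\mathrm{id}$. The whole construction commutes with translation by $N$.

**Step 6: injectivity.** The set $G(P_I)$ lies within $Ct_I$ of $\psi(I)$, so $G$ extends continuously by $\psi$ to $y=0$. It maps the open half-plane into itself and is at bounded distance from the identity. Hence it has degree one.

In the open half-plane, $G$ is locally Lipschitz and its Jacobian is locally bounded below. By Reshetnyak's theorem it is open and discrete, with positive local degree. Every point therefore has exactly one preimage. The bounds on $DG$ and $J_G$ make the inverse locally Lipschitz. ∎

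## 4. Replacement in a Jordan domain

For $N\in\mathbb N$, let $e(z)=\exp(2\pi iz/N)$. Put $R=\{\exp(-6\pi/N)\le|\zeta|\le1\}$ if $N>1$, and $R=\overline{\mathbb D}$ if $N=1$.

**Proposition 3.** There are absolute constants $C,H\ge1$ with the following property. Let $D$ be a Jordan domain, let $\varphi:\overline{\mathbb D}\to\overline D$ be a Riemann map, and put $Z=\varphi(R)$. Let $u$ be admissible near $Z$. Assume:

(i) $u(\varphi(e(s)))=e(\psi(s))$ for $s\in\mathbb R$, where $\psi$ is an increasing homeomorphism with $\psi(s+N)=\psi(s)+N$ and $|\psi(s)-s|\le1/3$.

(ii) $|u(\varphi(\zeta))-\zeta|\le2/N$ on $R$.

(iii) $\int_{Z\cap u^{-1}(E)}J_u\le|E|$ for all Borel sets $E$.

Then there is a homeomorphism $v:\overline D\to\overline{\mathbb D}$, locally bi-Lipschitz in $D$, with $v=u$ on $\partial D$ and $v=\varphi^{-1}$ on $D\setminus Z$. For almost every $x\in Z\cap D$ and every nonincreasing $\vartheta\ge0$,
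$$|Dv(x)|\le CL(x),\qquad\text{where }L(x)=\sup_{x'\in Z\setminus\{x\}}\frac{|u(x)-u(x')|}{|x-x'|}, \tag{8}$$
$$\vartheta(HJ_v(x))\le C\,M\big(1_Z\,\vartheta(J_u)\big)(x). \tag{9}$$

*Proof.* For $I$ with midpoint $o$, put
$$z_I=e(o+i|I|),\quad x_I=\varphi(z_I),\quad d_I=\operatorname{dist}(x_I,\partial D),\quad E_I=\varphi(e(P_I)).$$
By Koebe's distortion theorem, $|(\varphi\circ e)'|\asymp d_I/|I|$ on $P_I$. Consequently $|E_I|\asymp d_I^2$ and $E_I\subset B(x_I,Cd_I)$. Neighbours satisfy $d_I\asymp d_{I'}$ and $|x_I-x_{I'}|\le Cd_I$. With $Q_I=I\times[0,|I|]$, define
$$m_I=N^2\int_{E_I}J_u,\qquad a_I=N\operatorname{diam}u(\varphi(e(Q_I))),$$
$$b_I=Nd_I\sup_{\rho\ge d_I}\rho^{-1}\operatorname{osc}_{Z\cap B(x_I,\rho)}u.$$
The numbers $b_I$ are comparable for neighbours. They tend to zero uniformly as $|I|\to0$, by uniform continuity of $u$ and $\varphi$. Also,
$$b_I\le CNd_IL(x)\qquad\text{for }x\in Z\cap B(x_I,Cd_I). \tag{10}$$

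We claim that
$$a_I\le C\min(1,b_I)\ \text{ for all }I,\qquad b_I\ge c\ \text{ if }|I|=1. \tag{11}$$
The bound $a_I\le C$ follows from (ii). For the rest, we use a classical fact [Po, Cor. 4.18]. If a boundary arc has harmonic measure at least $\alpha$ seen from $z\in\mathbb D$, then some hyperbolic ray from $z$ to that arc has $\varphi$-image of diameter at most $C(\alpha)\operatorname{dist}(\varphi(z),\partial D)$. Call such a ray *short*. Below, $\alpha$ is always an absolute constant.

Suppose first that $|I|>2^{-10}$. Take a short ray from $z_I$ to a point $e(s_1)$ with $s_1\in I$. Take another to a point $e(s_2)$ with $|s_2-\psi(s_1)-\frac12|\le\frac1{20}$. By (i), $\psi(s_2)-\psi(s_1)\in[\frac1{10},\frac9{10}]$. The values of $u\circ\varphi$ at the two endpoints are therefore at least $c/N$ apart. Hence $b_I\ge c$, and (11) holds.

Now suppose $|I|\le2^{-10}$. The geodesic joining $e(o\pm4|I|)$ cuts off a hyperbolic half-plane whose closure contains $e(Q_I)$. The point $z$ of this geodesic nearest to the origin is at bounded hyperbolic distance from $z_I$. Take short rays from $z$ to the arcs
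$$e([o-5|I|,o-4|I|])\quad\text{and}\quad e([o+4|I|,o+5|I|]),$$
ending at $e(s_1)$ and $e(s_2)$. These rays do not enter that half-plane. Together with $e([s_1,s_2])$, they bound a Jordan domain $U$ with $e(Q_I)\subset\overline U\subset R$.

The image of the two rays under $u\circ\varphi$ has diameter at most $Cb_I/N$. By (i), $\psi(s_2)-\psi(s_1)<3/4$. So the image of $e([s_1,s_2])$ is at most three quarters of the circle, and its diameter is comparable to the distance between its endpoints. Thus $\operatorname{diam}u(\varphi(\partial U))\le Cb_I/N$. Lemma 1(a) gives $a_I\le Cb_I$, which completes the proof of (11).

Choose an absolute $C_0$ with $C_0b_I\ge1$ for $|I|=1$, and put
$$t_I=\min\Big(1,\ C_0\min_{I'\supset I}b_{I'}\Big).$$
Condition (E1) follows from the properties of $b_I$, since ancestors of adjacent intervals are equal or adjacent. Because $a_I$ increases with $I$, (11) gives $a_I\le Ct_I$. This implies (E2), as $|\psi(I)|\le Ca_I$.

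For the intervals occurring in (E3), all the sets $u(E_I)$ lie in one disc of radius $Cr/N$. These intervals lie in an interval of length four, so the sets $E_I$ have bounded overlap. Hypothesis (iii) now gives (E3), with an absolute $\Lambda$.

Let $G$ be given by Lemma 2. Set $v=e\circ G\circ e^{-1}\circ\varphi^{-1}$, with $v(\varphi(0))=0$. This is well defined by periodicity. The strip $0\le y\le3$ is invariant under $G$, and $|e'|\asymp1/N$ there. So (3) and (10) give, for almost every $x\in E_I$,
$$|Dv(x)|\le\frac{Ct_I}{Nd_I}\le CL(x),\qquad J_v(x)\ge\frac{c\,m_I}{N^2d_I^2}\ge\frac{c'}{|E_I|}\int_{E_I}J_u.$$
Every remaining point of $Z\cap D$ is at bounded hyperbolic distance from some $x_I$ with $|I|=1$. The same estimates hold there, because $t_I=1$ and $m_I\le C$.

Take $H=\max(1,2/c')$. By Chebyshev's inequality, $J_u\le HJ_v(x)$ on at least half of $E_I$. Hence $\vartheta(HJ_v(x))\le2|E_I|^{-1}\int_{E_I}\vartheta(J_u)$, which gives (9). ∎

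## 5. The cut-off

Let $S_\delta=\{1-\delta<|x|<1+\delta\}$.

**Proposition 4.** Let $\det A>0$. There is $C_A=C(A,p,\theta)$ such that, for every $\delta\in(0,1/2)$, the following holds for some $\varepsilon>0$. If $u$ is admissible on $B_2$ and $\sup|u-Ax|\le\varepsilon$, then there are admissible maps $v^\pm$ on $B_2$ with
$$v^-=Ax,\ \ v^+=u\ \text{ on }B_{1-\delta},\qquad v^-=u,\ \ v^+=Ax\ \text{ outside }B_{1+\delta},$$
$$\int_{S_\delta}\Phi(Dv^\pm)\le C_A\int_{S_\delta}\Phi(Du).$$
If $u$ is injective, so are $v^\pm$.

*Proof.* Replacing $u$ by $A^{-1}u$ and $\theta(t)$ by $\theta(t\det A)$, we may assume $A=\mathrm{Id}$. It suffices to treat all late terms of an arbitrary admissible sequence $u_j$ converging uniformly to the identity. Put $\omega=\delta/(100H_1)$, where $H_1\ge H$ is an absolute constant fixed below.

By Lemma 1(c), there are radii $r_j\to1$ such that $D_j=u_j^{-1}(B_{r_j})$ is a Jordan domain whose boundary is parametrized by $\zeta\mapsto u_j^{-1}(r_j\zeta)$. These parametrizations converge uniformly to the identity. By Radó's theorem [Po, Thm. 2.11], so do the Riemann maps $\varphi_j:\overline{\mathbb D}\to\overline{D_j}$ normalized by $\varphi_j(0)=0$ and $\varphi_j'(0)>0$.

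Fix $N$ with $R\subset S_{\omega/4}$. For large $j$, Proposition 3 applies to $u_j/r_j$ and gives a map $v_j$. On $\overline{B_{1-\omega/2}}$, the maps $r_jv_j=r_j\varphi_j^{-1}$ converge to the identity in $C^1$. Use a fixed smooth cut-off inside this disc to make them equal to the identity on $B_{1-\omega}$. For large $j$, this preserves injectivity and the image of the disc. Extend by $u_j$ outside $D_j$, and call the result $w^-$.

To construct $w^+$, conjugate by $z\mapsto1/z$, carry out the same construction with $\omega/2$ in place of $\omega$, and conjugate back. This is possible because Proposition 3 uses the map only near $Z$, and (2) is invariant under the conjugation. Derivatives near the unit circle change by bounded factors, which we absorb by choosing $H_1$. The map $w^+$ equals $u_j$ in $D_j$ and the identity outside $B_{1+\omega}$.

In (8), use Lemma 1(b) when $|x-x'|<\omega$, and uniform closeness to the identity otherwise. This bounds $L$ by $C+CM(1_{S_\delta}|Du_j|)$. Apply (9) with $\vartheta=\theta^{1/p}$, suitably rescaled for $w^+$. The maximal theorem and $\Phi\ge1$ give
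$$\int_{S_\omega}\big(|Dw^\pm|^p+\theta(H_1J_{w^\pm})\big)\le C\int_{S_\delta}\Phi(Du_j). \tag{12}$$
Also $w^\pm(S_\omega)\subset S_{2\omega}$ for large $j$.

It remains to remove the factor $H_1$. Let $T^\pm$ be radial maps whose profiles have slope $2H_1$ on $[1-2\omega,1+2\omega]$. On the side where $w^\pm=u_j$, the profile is the identity. On the other side, it has slope $1/2$ until it meets the identity, and then equals the identity.

Thus $T^\pm=\mathrm{id}$ outside $S_{\delta/2}$, and $|DT^\pm|\le C$. Their Jacobians are at least $H_1$ on $S_{2\omega}$ and at least $1/4$ everywhere. Put $v^\pm=T^\pm\circ w^\pm$. On $S_\omega$, its energy is controlled by (12). At almost every other point, either $w^\pm=\mathrm{id}$ and $\Phi(Dv^\pm)\le C$, or $w^\pm=u_j$ and $J_{v^\pm}\ge J_{u_j}$. The estimate follows. ∎

## 6. Approximation

**Lemma 5.** Let $u$ be admissible on a bounded domain $\Omega$, with $\int_\Omega\Phi(Du)<\infty$. There are admissible maps $u_n\to u$, uniformly and in energy, each equal to $u$ outside a compact subset of $\Omega$, with the following property. The map $u_n$ is affine on each of finitely many disjoint open discs, whose union $V_n$ satisfies $|\Omega\setminus V_n|\to0$. If $u$ is injective, then $u_n$ is injective with the same image.

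*Proof.* Fix $\eta>0$. Almost every $x_0$ is a point of differentiability with $A=Du(x_0)$ of positive determinant, an $L^p$ Lebesgue point of $Du$, and a Lebesgue point of $\Phi(Du)$. At such a point, choose $\delta<\eta$ with $(C_A+1)\Phi(A)|S_\delta|<\eta$.

For all small $r$, apply Proposition 4 to $(u(x_0+rx)-u(x_0))/r$ and scale $v^-$ back. This gives a modification $v$ of $u$ in $B'=B(x_0,(1+\delta)r)$ that is affine on $B(x_0,(1-\delta)r)$ and satisfies
$$\sup|v-u|\le\eta,\qquad\int_{B'}\big(|Dv-Du|^p+|\Phi(Dv)-\Phi(Du)|\big)\le C\eta|B'|.$$
By Vitali's covering theorem, finitely many disjoint discs of this kind cover $\Omega$ up to measure $\eta$. Make the modifications in these discs, and let $\eta\to0$. ∎

We next regularize the remaining small set, in two situations.

- **(I)** $u$ and $\Omega$ are as in Theorem B.
- **(II)** $p\ge2$, $u\in W^{1,p}_{loc}(\mathbb R^2;\mathbb R^2)$ equals $Ax$ outside $B_1$, $\det A>0$, and $\int_{B_1}\Phi(Du)<\infty$. Here $\Omega=B_{1+\eta}$ for a fixed $\eta\in(0,1)$.

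**Lemma 6.** There is an absolute constant $H_*$ such that, in both cases, there are maps $w_n$ satisfying the following.

- $\Phi(Dw_n)\in L^\infty_{loc}(\Omega)$.
- $w_n-u\to0$ uniformly and in $W_0^{1,p}(\Omega)$.
- The functions $\theta(H_*J_{w_n})$ are equi-integrable on $\Omega$.

In case (I), $w_n$ is a homeomorphism onto $u(\Omega)$. In case (II), $w_n=Ax$ near $\partial\Omega$.

*Proof.* Take $u_n,V_n$ from Lemma 5. In case (II), apply that lemma in $B_1$ and add $\Omega\setminus\overline{B_1}$ to $V_n$. Put $Y=u(\Omega)=u_n(\Omega)$; in case (II) this is $A\Omega$. The set $u_n(V_n)$ is open, and its preimage is $V_n$ because fibres are connected. Choose compact sets $K_n\subset V_n$ with $|\Omega\setminus K_n|\to0$.

*The covering.* Fix $n$ and let $F=Y\setminus u_n(V_n)$. Take a sufficiently small positive $\frac1{100}$-Lipschitz function $\rho$ on $Y$. Choose a maximal disjoint family of discs $B(y_i,\rho(y_i)/3)$ with $y_i\in F$.

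The discs $B^i=B(y_i,\rho(y_i))$ cover $F$. Their closed doubles lie in $Y\setminus u_n(K_n)$ and form a locally finite family in $Y$, which is finite in case (II). Each double meets boundedly many others, all of comparable radius. So the discs split into an absolute number $k_0$ of families, each with pairwise disjoint closed doubles.

*The replacements.* Start with $w^0=u_n$. In round $k$, consider each $B^i$ in the $k$-th family. Choose a concentric disc $\widehat B^i$ between $B^i$ and its double for which the conclusion of Lemma 1(c) holds for $w^{k-1}$. Let $D^i$ be its preimage.

Normalize $\widehat B^i$ to the unit disc. Choose the Riemann map $\varphi$ of $D^i$ so that $w^{k-1}\circ\varphi$ fixes the cube roots of unity. Then the hypotheses of Proposition 3 hold with $N=1$. Let $w^k$ be the result of making all these replacements. In case (I) it is again a homeomorphism onto $Y$.

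The points $w^k(x)$ and $u_n(x)$ are equal or joined by a chain of at most $k_0$ doubles. By taking $\rho$ small, we can therefore ensure $|w^k-u_n|\le1/n$. In case (I), continuity of $u_n^{-1}$ lets us also ensure $3\operatorname{diam}D^i<\operatorname{dist}(D^i,\partial\Omega)$.

*The estimates.* Let $\Omega^*=\Omega$ in case (I) and $\Omega^*=B_{20}$ in case (II). Put
$$f_k=1_{\Omega^*}\big(|Dw^k|+\theta(H^kJ_{w^k})^{1/p}\big).$$
On the sets $D^i$, Lemma 1(b), (8) and (9) give
$$f_k\le CMf_{k-1}. \tag{13}$$
Elsewhere this inequality is trivial. In particular, the replacements glue to an admissible map, and $w^k-w^{k-1}\in W_0^{1,p}(\Omega)$.

Call $y\in Y$ *regular at stage $k$* if $f_k$ is essentially bounded near every point of $(w^k)^{-1}(y)$. At stage $0$, all points of $u_n(V_n)$ are regular. Round $k$ makes every point of its discs $\widehat B^i$ regular, and leaves the fibres over other points unchanged. Those other points stay regular if they were regular before, by (13): the maximal function of an $L^p$ function is locally bounded wherever the function is. After $k_0$ rounds, all of $Y$ is regular.

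Set $w_n=w^{k_0}$ and $H_*=H^{k_0}$. Since $\theta(0+)=\infty$, regularity gives $\Phi(Dw_n)\in L^\infty_{loc}$. By (13), $f_{k_0}\le CM^{k_0}f_0$. The right side converges in $L^p$ as $n\to\infty$, because $u_n\to u$ in energy. Hence $|Dw_n|^p+\theta(H_*J_{w_n})$ is equi-integrable. Finally, $w_n=u_n$ on $K_n$, so $Dw_n\to Du$ in measure and therefore in $L^p$. ∎

If $\theta(t/2)\le C\theta(t)$, then already $w_n\to u$ in energy. For general $\theta$, we use the stretching theorem of Fischer and Kneuss [FK, Section 2] in the following form.

> Let $O$ be a smooth bounded planar domain, let $H_*>1$, and let $F_n\subset O$ be measurable with $|F_n|\to0$. For large $n$, there are bi-Lipschitz maps $T_n:\overline O\to\overline O$, equal to the identity on $\partial O$ and uniformly Lipschitz, that converge to the identity uniformly and in $W^{1,1}$. They satisfy $J_{T_n}\ge H_*$ a.e. on $F_n$ and $J_{T_n}\ge1-o(1)$ a.e. on $O$.

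**Lemma 7.** In both cases, there are locally Lipschitz maps $z_n\to u$, uniformly and in energy on $\Omega$. In case (I), they are locally bi-Lipschitz homeomorphisms. In case (II), they are Lipschitz and equal $(1+\varepsilon_n)Ax$ on $\partial\Omega$, with $\varepsilon_n\to0$.

*Proof.* Let $O$ be a disc containing $u(\Omega)$ in case (I), and let $O=A\Omega$ in case (II). Choose $\varepsilon_n\downarrow0$ so slowly that
$$\mathcal E_n=\{(1+\varepsilon_n)J_{w_n}<\min(1,J_u)\}$$
has measure tending to zero. Then $F_n=w_n(\mathcal E_n)$ satisfies $|F_n|\le|\mathcal E_n|$. Take $T_n$ as above. Keeping $\mathcal E_n$ fixed, enlarge $\varepsilon_n\to0$ so that $(1+\varepsilon_n)J_{T_n}\ge1$.

Put $z_n=(1+\varepsilon_n)T_n\circ w_n$. Then $|Dz_n|\le C|Dw_n|$. We have $J_{z_n}\ge H_*J_{w_n}$ on $\mathcal E_n$, and $J_{z_n}\ge\min(1,J_u)$ elsewhere. Hence $\Phi(Dz_n)$ is equi-integrable.

The maps $w_n$ satisfy (2), and $J_{w_n}\to J_u>0$ in measure. So sets whose measures tend to zero have $w_n$-preimages whose measures tend to zero. It follows that $DT_n\circ w_n\to\mathrm{Id}$ in measure, and hence $Dz_n\to Du$ in measure. ∎

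**Proof of Theorem B.** Lemma 7 gives locally bi-Lipschitz approximations. For doubling $\theta$, Lemma 6 gives them with the same image and boundary values. It remains to make a locally bi-Lipschitz homeomorphism piecewise affine.

We use [DP, Thms. 1.1 and 1.2]. An orientation-preserving bi-Lipschitz map on a bounded open set can be approximated, uniformly and in $W^{1,p}$, by locally finitely piecewise affine homeomorphisms. These have the same image and boundary values, and uniformly bounded bi-Lipschitz constants. If the set is polygonal and the boundary values are piecewise affine, finitely many pieces suffice. Because of the uniform bounds, these approximations converge in energy.

Exhaust $\Omega$ by polygonal open sets $\Omega_1\Subset\Omega_2\Subset\cdots$. Apply the first statement in disjoint relatively compact neighbourhoods of the boundaries $\partial\Omega_k$. Then apply the second in $\Omega_1$ and in each $\Omega_{k+1}\setminus\overline{\Omega_k}$. Choose the errors to have arbitrarily small sum. ∎

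**Proposition 8.** Let $p\ge2$ and $\det A>0$. Every $u\in Ax+W_0^{1,p}(B_1;\mathbb R^2)$ satisfies
$$\int_{B_1}W(Du)\ge|B_1|\,W^{qc}(A).$$
Thus, under (1), Morrey's quasiconvexity is equivalent to $W^{1,p}$-quasiconvexity.

*Proof.* We may assume that the energy is finite, so that we are in case (II). Extend the maps $z_n$ of Lemma 7 to $B_{1+2\eta}$ by interpolating between $(1+\varepsilon_n)Ax$ and $Ax$. On the added annulus, the gradients converge uniformly to $A$. These are Lipschitz test maps, so in the limit
$$|B_{1+2\eta}|\,W^{qc}(A)\le\int_{B_1}W(Du)+|B_{1+2\eta}\setminus B_1|\,W(A).$$
Let $\eta\to0$. ∎

## 7. Proof of Theorem A

Adding a constant, we may assume $W\ge0$.

**Lower bound.** We may assume that the lower limit is a finite limit. By (1), after passing to a subsequence, $W(Du_j)\,dx$ and $\Phi(Du_j)\,dx$ converge weakly-* to finite measures $\mu$ and $\nu$. Let $\mu',\nu'$ be the densities of their absolutely continuous parts. It suffices to show that $\mu'(x_0)\ge W^{qc}(Du(x_0))$ for almost every $x_0$.

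Take a point $x_0$ where $u$ is $L^1$-differentiable and where the blow-ups of $\mu,\nu$ converge to $\mu'(x_0)\,dx$ and $\nu'(x_0)\,dx$. Almost every point has these properties. Put $A=Du(x_0)$. A diagonal argument gives $r_k\to0$ and $j_k\to\infty$ such that
$$v_k(x)=\frac{u_{j_k}(x_0+r_kx)-u(x_0)}{r_k}$$
converges to $Ax$ in $L^1(B_3)$, has bounded energy on $B_3$, and satisfies there
$$W(Dv_k)\,dx\overset*\rightharpoonup\mu'(x_0)\,dx,\qquad\Phi(Dv_k)\,dx\overset*\rightharpoonup\nu'(x_0)\,dx.$$

The maps $v_k$ are admissible. The estimate on circles in the proof of Lemma 1 gives
$$(\operatorname{osc}_{B(x,\rho)}v_k)^2\log(1/\rho)\le C\int_{B_3}|Dv_k|^2\qquad(x\in B_2,\ \rho<1).$$
Hence $v_k\to Ax$ uniformly on $B_2$.

Also $J_{v_k}\to\det A$ in distributions. If $\det A\le0$, then the positive functions $J_{v_k}$ tend to zero in $L^1_{loc}$. This contradicts the bound on $\int\theta(J_{v_k})$. Thus $\det A>0$.

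Fix $\delta$. For large $k$, Proposition 4 gives a map $v_k^+$ that equals $v_k$ on $B_{1-\delta}$ and $Ax$ outside $B_{1+\delta}$. By Proposition 8, rescaled to $B_{1+\delta}$,
$$|B_{1+\delta}|\,W^{qc}(A)\le\int_{B_1}W(Dv_k)+CC_A\int_{S_\delta}\Phi(Dv_k).$$
As $k\to\infty$, the right side tends to $|B_1|\mu'(x_0)+CC_A|S_\delta|\nu'(x_0)$. Since $C_A$ does not depend on $\delta$, letting $\delta\to0$ proves the lower bound.

**Upper bound.** If $\int_\Omega W^{qc}(Du)=\infty$, take $u_j=u$. Otherwise $u$ has finite energy, because Jensen's inequality gives $W^{qc}\ge c\Phi-C$.

The function $W^{qc}$ is continuous on $\{\det>0\}$. To see this, extend a test map for $A$ to one for a nearby $A'$ by interpolating across an annulus of width $|A-A'|^{1/2}$, and then exchange the roles of $A$ and $A'$. Since $0\le W^{qc}\le C\Phi$, the maps $u_n$ of Lemma 5 satisfy
$$\int_{V_n}W^{qc}(Du_n)\to\int_\Omega W^{qc}(Du),\qquad\int_{\Omega\setminus V_n}W(Du_n)\to0.$$

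Fill each disc of $V_n$, up to a null set, with small disjoint discs. In these, insert rescaled copies of a nearly optimal test map. This gives $\tilde u_n\in u+W_0^{1,p}$ with $|\tilde u_n-u_n|\le1/n$ and
$$\limsup\int_\Omega W(D\tilde u_n)\le\int_\Omega W^{qc}(Du).$$
By (1), $\tilde u_n\rightharpoonup u$ in $W^{1,p}$. The lower bound then shows that the energies converge.

Finally, if $W=W^{qc}$, part (1) is lower semicontinuity. If $W^{qc}(A)<W(A)$ for some $A$, part (2) with $u=Ax$ shows that lower semicontinuity fails. ∎
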